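\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\wfd}{wfd}
\DeclareMathOperator{\gfd}{gfd}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\bG}{\bar G}

\title{The Global Dimension of Classical and Quantized Schur Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The global dimension of the Schur algebra $S(n,r)$ is determined for all $n$ and $r$, over every field and over the integers. The same is done for the $q$-Schur algebra over every field, for every non-zero $q$. In the classical case the answer was known for $n\geq r$, for $n\leq 3$, in characteristic $p>n$, and for $p=n$ dividing $r$. In general it depends on the $p$-adic expansions of both $n$ and $r$. The proof combines Ringel duality with a vanishing theorem for extensions of Frobenius twists, which is read off from the abacus. It also gives the global dimensions of the blocks of $q$-Schur algebras in characteristic zero and of a family of generalized Schur algebras.
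\end{abstract}

\maketitle

\section{Introduction}

\subsection{Schur algebras and their cohomology}
Let $k$ be a field of characteristic $p>0$. The global dimension of the Schur algebra $S(n,r)$ is the largest $i$ such that $\Ext^i_{GL_n}(M,M')\neq0$ for some polynomial representations $M,M'$ of degree $r$. It is finite, by work of Akin and Buchsbaum \cite{AB} and of Donkin \cite{Do86}.

For $n\geq r$, Totaro \cite{To} showed that it equals $2(r-\alpha_p(r))$, where $\alpha_p(r)$ is the sum of the $p$-adic digits of $r$. In the same range, Donkin \cite[Section 4.8]{Do} treated $q$-Schur algebras, and Fang, Hu and Koenig \cite{FHuK} treated blocks. For $n<r$, Parker \cite{Pa1,Pa2} settled the cases $n\leq3$, $p>n$, and $p=n$ with $r$ divisible by $p$, together with some quantum analogues. As far as we know, the general problem for $p\leq n<r$ has remained open. This article solves it.

\subsection{The main result}
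For classical Schur algebras the result is as follows.

{\em Let $p$ be odd. For all $n\geq1$ and $r\geq0$,
\begin{equation}\label{closed}
\gldim S(n,r)=2\max\sum_{i\geq0}\Bigl((p^i-1)k_i+(m_i-1)\fl{k_i/p}\Bigr),
\end{equation}
where the maximum runs over all integers $k_i\geq0$ and $0\leq m_i<p$ with
\[
\sum k_ip^i=r,\qquad \sum m_ip^i\leq n,\qquad m_i\neq0\text{ whenever }k_i\neq0.
\]
For $p=2$ the formula holds if one also allows $m_i=2$, in which case $(m_i-1)\fl{k_i/p}$ is replaced by $\fl{k_i/4}$.}

For instance, if $n=n_0+n_1p+\dots+n_ap^a$ and none of these digits is zero, then
\[
\gldim S(n,r)=2(p-1)\sum_{i=1}^a\fl{r/p^i}+2(n_a-1)\fl{r/p^{a+1}}.
\]
Formula (\ref{closed}) comes from a recursion, the Main Theorem \ref{main}, which covers all $q$-Schur algebras over all fields.

Our starting point is the comparison of generalized Schur algebras by Fang, Henke and Koenig \cite{FHK}, who applied Ringel duality to saturated sets of partitions with bounded row length. Here Ringel duality moves the problem from $S(n,r)$ to the algebra attached to the partitions of $r$ with rows of length at most $n$. Steinberg's tensor product theorem is then available on both sides of the duality. On the dual side it produces the lower bound. On the side of $GL_n$ it leads to a vanishing theorem, Theorem \ref{vanishing}, which shows that the lower bound is exact.

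\subsection{Outline of the article}
Section 2 lists the known results that we use. The proof of the Main Theorem has three parts:
\begin{itemize}
\item[(a)] estimates for moving beads on an abacus, and a procedure that removes beads from one runner (Section 3);
\item[(b)] a bound for the degrees of extensions between Frobenius twists and induced modules (Section 4);
\item[(c)] Ringel duality and filtration dimensions of simple modules in the range $n\geq r$ (Section 5).
\end{itemize}
They are assembled in Section 6, which also contains the results on blocks. Section 7 gives closed formulas, examples, and the applications to integral and to generalized Schur algebras.

\section{Setup and notation}

\subsection{Notation}
Let $k$ be a field of characteristic $p\geq0$ and let $0\neq q\in k$. Let $\ell$ be the least positive integer with $1+q+\dots+q^{\ell-1}=0$. If there is none, all $q$-Schur algebras $S_q(n,r)$ are semisimple, so we assume that $\ell$ exists. Then $\ell\geq2$. The classical case is $q=1$, $\ell=p$.

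We write $G=G(n)$ for the quantum general linear group of \cite{Do}, and $E$ for its natural module. Modules are finite dimensional. The simple, Weyl, induced and indecomposable tilting modules are $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$. For a composition $\alpha$, the tensor products of exterior and of symmetric powers of $E$ are $\Lambda^\alpha$ and $S^\alpha$. A bar marks the corresponding objects for the group scheme $\bG=GL_n$ over $k$. The pull-back of a $\bG$-module $M$ along the Frobenius morphism $G\to\bG$ is $M^F$.

The set of partitions of $r$ with at most $n$ parts is $\Lambda^+(n,r)$, ordered by dominance, and $\lambda'$ is the conjugate of $\lambda$. Each partition is uniquely of the form $\lambda^0+\ell\lambda^1$, where $\lambda^0$ and $\lambda^1$ are partitions and $\lambda^0_a-\lambda^0_{a+1}<\ell$ for all $a\geq1$. We put $|\lambda|_{>m}=\sum_{a>m}\lambda_a$ and $x_+=\max(x,0)$.

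\subsection{Schur algebras}
The following facts can be found in \cite{Do,Do96}, and for $q=1$ mostly also in \cite{Ja}. For (S4) see also \cite{Cox}.

\begin{itemize}
\item[(S1)] The algebra $S_q(n,r)$ and its quotients $S_q(n,r)/I_\Pi$, for saturated $\Pi\subseteq\Lambda^+(n,r)$, are quasi-hereditary and have a duality fixing the simple modules. Extension groups over these algebras agree with those over $G$.
\item[(S2)] The module $T(\lambda)$ is a summand of $\Lambda^{\lambda'}$. Duals of tilting modules are tilting. Good filtrations and Weyl filtrations are preserved by tensor products, by restriction to Levi subgroups, and by the exact truncation functor from $G(N)$ to $G(n)$ for $N\geq n$. Truncation sends $L(\lambda)$ to $L(\lambda)$ or to zero, and is an equivalence in degrees at most $n$.
\item[(S3)] (Ringel duality.) For $\lambda,\mu\in\Lambda^+(n,r)$ and $N\geq r$,
\[
\Ext^i_{G(n)}(\nabla(\lambda),\nabla(\mu))\simeq\Ext^i_{G(N)}(\Delta(\lambda'),\Delta(\mu')).
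\]
\item[(S4)] Partitions in the same block of $S_q(n,r)$ have the same $\ell$-core.
\item[(S5)] We have $L(\lambda)\simeq L(\lambda^0)\otimes\bar L(\lambda^1)^F$, and $L(\lambda^0)$ embeds in $E^{\otimes|\lambda^0|}$.
\item[(S6)] If $\gamma$ is a composition of $r$ with at most $n$ parts, then $S^\gamma$ is an injective $S_q(n,r)$-module, and $\dim\Hom(M,S^\gamma)$ is the dimension of the $\gamma$-weight space of $M$.
\item[(S7)] For $y\in\mathbb Z^n$ let $H(y)$ be the derived induction, from the negative Borel subgroup to $G$, of the weight $(y_a-n+a)_a$. If $y$ is strictly decreasing, then $H(y)$ is the induced module, placed in degree zero. If $y_a=y_{a+1}$, then $H(y)=0$. If $0<y_{a+1}-y_a<\ell$, then $H(y)\simeq H(s_ay)[-1]$, where $s_a$ exchanges these two entries.
\end{itemize}
The last assertion is the rank one calculation of \cite[II.5.2--5.4]{Ja} and \cite[Section 3]{Do96}; in the stated range the rank one modules involved are simple.

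If $\mu$ is maximal among the labels in a good filtration of a module, then $\nabla(\mu)$ is a quotient and the kernel has a good filtration. If $\mu$ is minimal, then $\nabla(\mu)$ is a submodule and the cokernel has a good filtration.

\subsection{Filtration dimensions}\label{fd}
The {\it Weyl filtration dimension} $\wfd M$ is the largest $i$ with $\Ext^i(M,\nabla(\mu))\neq0$ for some $\mu$. The {\it good filtration dimension} $\gfd M$ is defined dually, using $\Ext^i(\Delta(\mu),M)$; see \cite{FP,Pa1}. The two agree on simple modules. Since $\wfd M$ is the least length of a resolution of $M$ by modules with Weyl filtrations, it is subadditive on tensor products and does not increase under truncation or restriction to a Levi subgroup.

Let $h_q(n,r)$ be the largest Weyl filtration dimension of an $S_q(n,r)$-module. We put $h_q(0,0)=0$ and $h_q(0,r)=-\infty$ for $r>0$. We write $h(n,r)$ for the same number in the case $q=1$, and
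\[
h^+(m,d)=\max_{0\leq e\leq d}h(m,e).
\]
Thus $h^+(0,d)=h^+(1,d)=0$. If $p=0$, then $h(n,r)=0$ for all $n\geq1$.

By a theorem of Mazorchuk and Ovsienko \cite{MO}, the global dimension of a quasi-hereditary algebra with a duality fixing the simple modules is twice the largest Weyl filtration dimension of its modules. In particular,
\begin{equation}\label{twice}
\gldim S_q(n,r)=2h_q(n,r).
\end{equation}

The symmetric algebra of $E$ is Koszul. Its reduced bar complex in internal degree $a$ is therefore a coresolution of $\Lambda^a$, whose differentials are alternating sums of multiplication maps. Taking tensor products, we obtain for every composition $\alpha$ of $r$ a coresolution $B(\alpha)$ of $\Lambda^\alpha$ with
\begin{equation}\label{bar}
B(\alpha)^{r-t}=\bigoplus_\gamma S^\gamma,
\end{equation}
where $\gamma$ runs through the refinements of $\alpha$ into $t$ positive parts. For $n\geq r$ this is an injective resolution, by (S6).

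Each polynomial $\nabla(\mu)$ is a quotient of $\Lambda^{\mu'}$ by a module with a good filtration. So for polynomial $M$, the number $\wfd M$ is also the largest $i$ with $\Ext^i(M,\Lambda^\alpha)\neq0$ for some $\alpha$. Hence
\begin{equation}\label{crude}
h_q(n,r)\leq r,
\end{equation}
first for $n\geq r$, and then for all $n$ by truncating the simple modules.

\section{Combinatorics}

\subsection{Moving beads}
The {\it beads} of a dominant weight $\mu\in\mathbb Z^n$ are the distinct integers $\mu_a+n-a$. A {\it runner} is a residue class modulo $\ell$. Two partitions with at most $n$ parts have the same $\ell$-core if and only if they have the same number of beads on each runner.

We say that $\mu$ has {\it type $(j,m)$} if there is a set of $j$ runners which carries all its beads, and one runner in this set carries at most $m$ beads. Empty runners are allowed in the set, so a weight has many types.

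A {\it $d$-move} chooses $d$ beads and lowers each of them by $\ell$, in such a way that the $n$ resulting integers are distinct. It preserves types. Its {\it spin} is the number of pairs $(x,y)$, with $x$ a chosen bead and $y$ an unchosen bead, such that $x-\ell<y<x$. Up to normalization this is the spin of a ribbon strip in the sense of Lascoux, Leclerc and Thibon \cite{LLT}.

\begin{lem}\label{spin}
A $d$-move applied to a weight of type $(j,m)$ has spin at most $(j-1)d-(d-m)_+$.
\end{lem}
\begin{proof}
A chosen bead $x$ contributes at most $j-1$ to the spin. Call it full if it contributes exactly $j-1$. Then the interval $(x-\ell,x]$ contains a bead on each of the $j$ runners, and $x$ is the only chosen bead in it. So the intervals of distinct full beads are disjoint, and there are at most $m$ full beads.
\end{proof}

\begin{lem}\label{paths}
Let $\gamma$ be an $\ell$-core with at most $n$ parts, whose beads occupy exactly $j$ runners, and let $w\geq0$. There are a partition $\mu\in\Lambda^+(n,|\gamma|+\ell w)$ and a sequence of $w$ successive $1$-moves from $\mu$ to $\gamma$ with total spin $(j-1)w$. The total spins of all sequences of $1$-moves from $\mu$ to $\gamma$ have the same parity.
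\end{lem}
\begin{proof}
For $\gamma$, the interval $[0,\ell)$ contains $j$ beads. Choose the largest $x$ such that $[x,x+\ell)$ contains $j$ beads. Then $x$ is a bead and $x+\ell$ is not. Raising $x$ to $x+\ell$ is the inverse of a $1$-move of spin $j-1$, and afterwards $(x,x+\ell]$ contains $j$ beads. Do this $w$ times to obtain $\mu$.

A $1$-move of spin $s$ changes the order of the beads by a cycle of length $s+1$, and it preserves the order along each runner. So the permutation produced by a sequence depends only on $\mu$ and $\gamma$, and its sign determines the parity of the total spin.
\end{proof}

\subsection{Reductions of partitions}
Here all partitions have at most $n$ parts. The beads of $\mu$ form maximal sets of consecutive integers, which we call {\it clusters}. Their sizes $a_1,\dots,a_t$, listed from the lowest cluster upwards, are the multiplicities of the entries of $(\mu_1,\dots,\mu_n)$, zero entries included. Put
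\[
\rho(\mu)=\sum_{i=1}^t\fl{a_i/\ell}.
\]
A partition $\mu^-$ is a {\it reduction} of $\mu$ if one of the following holds:
\begin{itemize}
\item[(R1)] $\mu=\mu^-+(1^a)$ for some $1\leq a\leq n$;
\item[(R2)] $\mu$ arises from $\mu^-$ by adding $s\geq1$ boxes, and $\mu$ dominates every partition which arises from $\mu^-$ by adding $s$ boxes and has the same core as $\mu$.
\end{itemize}

\begin{lem}\label{reduce}
If $\mu$ has no reduction $\mu^-$ with $\rho(\mu^-)=\rho(\mu)$, then $\mu$ has type $(\ell,\rho(\mu))$.
\end{lem}
\begin{proof}
A reduction (R1) changes $\rho$ only if it merges two clusters, neither of which has size divisible by $\ell$. Therefore $\mu_n=0$, neighbouring clusters are separated by a single gap, and $\ell\nmid a_t$ if $t\geq2$. Let $g_i$ be the gap just above the $i$-th cluster, for $1\leq i<t$.

Suppose that $a_u\not\equiv-1\pmod\ell$ for some $u<t$, and take the largest such $u$. Since $g_i-g_{i-1}=a_i+1$, the gaps $g_u,\dots,g_{t-1}$ lie on one runner $z$. Define $\mu^-$ by moving the bead $g_i+1$ to $g_i$, for $u\leq i<t$. Its cluster sizes are
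\[
a_1,\dots,a_{u-1},\ a_u+1,\ a_{u+1},\dots,a_{t-1},\ a_t-1,
\]
so $\rho(\mu^-)=\rho(\mu)$.

We check (R2) with $s=t-u$. Adding a box raises a bead by one. Suppose we add $s$ boxes to $\mu^-$ and reach the core of $\mu$, and let $c_y$ be the number of steps from runner $y$ to runner $y+1$. The core determines all differences $c_y-c_{y-1}$, and $\sum c_y=s$. Hence all steps start on runner $z$. Thus we have raised $s$ distinct beads of $\mu^-$, each lying on runner $z$ and at the top of a cluster. The $s$ highest such beads are $g_u,\dots,g_{t-1}$, because $g_{t-1}+a_t$ is not on runner $z$. Raising these gives the most dominant result, which is $\mu$. So $\mu^-$ is a reduction, contrary to the hypothesis.

It follows that $a_i\equiv-1\pmod\ell$ for all $i<t$. Each cluster then starts at a multiple of $\ell$, so the runner $\ell-1$ carries exactly $\rho(\mu)$ beads.
\end{proof}

\section{Extensions of Frobenius twists}

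We say that an object of a bounded derived category is {\it built from} given objects if it is an iterated extension of copies of them, with no further shifts.

\subsection{Twisted exterior powers}

\begin{lem}\label{ribbon}
Let $\mu$ be a dominant weight. The module $\nabla(\mu)\otimes((\bar\Lambda^d)^*)^F$ is built from objects $\nabla(\lambda)[-s]$, with one factor for each $d$-move starting at $\mu$. Here $\lambda$ is the result of the move and $s$ is its spin.
\end{lem}
\begin{proof}
Let $x_1>\dots>x_n$ be the beads of $\mu$. Filter the second tensor factor by characters of the Borel subgroup and apply the tensor identity. This builds the module from the objects $H(y)$, where $y$ arises from $x$ by subtracting $\ell$ from $d$ chosen entries.

If $a<b$ and $y_a\leq y_b$, then $x_a$ is chosen, $x_b$ is not, and $0\leq y_b-y_a<\ell$. So (S7) applies at each step when we sort $y$ by exchanging adjacent entries that are out of order. If $y$ has a repeated entry, we get $H(y)=0$. Otherwise the number of exchanges is the spin $s$, and $H(y)\simeq\nabla(\lambda)[-s]$.
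\end{proof}

\subsection{Removing rows}
The next lemma concerns the classical group only.

\begin{lem}\label{rows}
Let $0\leq m\leq n$, and let $M$ be a polynomial $\bG$-module of degree $d$. Then $M$ is built from objects $\bar\Delta(\sigma)[u]$ with $\sigma\in\Lambda^+(n,d)$ and
\[
u\leq h^+(m,d)+|\sigma|_{>m}.
\]
\end{lem}
\begin{proof}
{\bf Step 1:} Every bounded complex $X$ of $S(n,d)$-modules is built from those $\bar\Delta(\sigma)[u]$ for which $\Hom(X,\bar\nabla(\sigma)[u])\neq0$.

Take a saturated set containing the labels of the composition factors of $H^*(X)$, and let $\sigma$ be maximal in it. Over the corresponding quotient algebra, $\bar\Delta(\sigma)$ is projective and $\bar\nabla(\sigma)$ is injective. So
\[
c_u:=[H^{-u}(X):\bar L(\sigma)]=\dim\Hom(X,\bar\nabla(\sigma)[u]),
\]
and there is a map $\bigoplus_u\bar\Delta(\sigma)[u]^{\oplus c_u}\to X$ whose cone has no factor $\bar L(\sigma)$ in its cohomology. For $\tau\neq\sigma$, the cone and $X$ have the same morphisms to all $\bar\nabla(\tau)[u]$. The claim follows by induction on the saturated set.

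{\bf Step 2:} It remains to show that $\Ext^u(M,\bar\nabla(\sigma))=0$ for $u>h^+(m,d)+s$, where $s=|\sigma|_{>m}$. For $m=n$ this holds by definition, and for $m=0$ by (\ref{crude}). Let $0<m<n$ and use induction on $s$.

Put $\sigma^t=(\sigma_1,\dots,\sigma_m)$ and $\sigma^b=(\sigma_{m+1},\dots,\sigma_n)$. Consider the Levi subgroup $K=GL_m\times GL_{n-m}$ and the modules
\[
Y=\bar\nabla(\sigma^t)\boxtimes\bar\nabla(\sigma^b),\qquad I=\Hom_K(S(n,d),Y).
\]
Projective $S(n,d)$-modules have Weyl filtrations over $K$, so they are acyclic for $\Hom_K(-,Y)$. Hence
\[
\Ext^u_{\bG}(X,I)\simeq\Ext^u_K(X,Y)
\]
for every $S(n,d)$-module $X$. Taking $X=\bar\Delta(\tau)$, we see that $I$ has a good filtration in which the multiplicity of $\bar\nabla(\tau)$ is the Littlewood--Richardson coefficient $c^\tau_{\sigma^t,\sigma^b}$.

If this coefficient is non-zero, then $\tau$ contains $\sigma^t$, so $|\tau|_{>m}\leq s$. Equality forces $\tau=\sigma$, with coefficient one. Thus $\sigma$ is minimal among the labels, and there is an exact sequence
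\[
0\to\bar\nabla(\sigma)\to I\to Q\to0
\]
with $Q$ filtered by modules $\bar\nabla(\tau)$ with $|\tau|_{>m}<s$.

Let $u>h^+(m,d)+s$. Then $\Ext^{u-1}(M,Q)=0$ by induction. Also $u>h(m,d-s)+h(n-m,s)$ by (\ref{crude}). So the K\"unneth formula, applied to the composition factors of $M$ over $K$, gives $\Ext^u_K(M,Y)=0$. Hence $\Ext^u(M,\bar\nabla(\sigma))=0$.
\end{proof}

\subsection{The vanishing theorem}
In Lemma \ref{rows} each box below row $m$ may cost one degree, while in Lemma \ref{spin} each such box saves one. The two effects cancel.

\begin{thm}\label{vanishing}
Let $\mu$ be a dominant weight of type $(j,m)$, with $0\leq m\leq n$. Let $T$ be a tilting $G$-module and $M$ a polynomial $\bG$-module of degree $d$. Then
\[
\Ext^i_G(T\otimes M^F,\nabla(\mu))=0\qquad\text{for }i>(j-1)d+h^+(m,d).
\]
\end{thm}
\begin{proof}
For a $\bG$-module $X$ put
\[
\mathcal E^i(X)=\Ext^i_G(T\otimes X^F,\nabla(\mu))\simeq\Ext^i_G(T,\nabla(\mu)\otimes(X^*)^F).
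\]
Let $\tau\in\Lambda^+(n,d)$. Apply Lemmas \ref{ribbon} and \ref{spin} once for each column of $\tau$, and note that $\sum_a(\tau'_a-m)_+=|\tau|_{>m}$. This shows that $\nabla(\mu)\otimes((\bar\Lambda^{\tau'})^*)^F$ is built from objects $\nabla(\lambda)[-s]$ with $s\leq(j-1)d-|\tau|_{>m}$. Since $T$ has a Weyl filtration and $\bar T(\tau)$ is a summand of $\bar\Lambda^{\tau'}$, we get
\[
\mathcal E^i(\bar T(\tau))=0\qquad\text{for }i>(j-1)d-|\tau|_{>m}.
\]
The module $\bar\Delta(\sigma)$ has a finite coresolution by sums of modules $\bar T(\tau)$ with $\tau\leq\sigma$, and these satisfy $|\tau|_{>m}\geq|\sigma|_{>m}$. Therefore
\[
\mathcal E^i(\bar\Delta(\sigma))=0\qquad\text{for }i>(j-1)d-|\sigma|_{>m}.
\]
Now let $i>(j-1)d+h^+(m,d)$. For each factor $\bar\Delta(\sigma)[u]$ in Lemma \ref{rows} we have $\mathcal E^{i-u}(\bar\Delta(\sigma))=0$. Hence $\mathcal E^i(M)=0$.
\end{proof}

\noindent{\bf Remark:} Consider a nilpotent matrix whose Jordan type is conjugate to the partition of $n$ given by the numbers of beads on the runners. If $j$ runners are occupied and the least occupied one carries $m$ beads, then $j$ is the size of its largest Jordan block, and $GL_m$ is a factor of its reductive centralizer. The shape of the bound was suggested by the role of these centralizers in the work of Achar and Hardesty \cite{AH} on tilting modules for $p>n$.

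\subsection{Extensions of top degree}

\begin{lem}\label{detect}
Let $B$ be a direct factor of $S_q(n,r)$, and let $t$ be the largest Weyl filtration dimension of a $B$-module. Suppose that $\Ext^t(X,\nabla(\mu))\neq0$ for a $B$-module $X$. Then there is a simple $B$-module $L(\lambda)$ such that
\[
\Ext^t\bigl(E^{\otimes|\lambda^0|}\otimes\bar L(\lambda^1)^F,\nabla(\mu)\bigr)\neq0.
\]
\end{lem}
\begin{proof}
We may take $X=L(\lambda)$ simple. By (S5) it embeds in the displayed tensor product. As $\nabla(\mu)$ is a $B$-module, $\Ext^{t+1}(-,\nabla(\mu))$ vanishes on the cokernel. So the embedding induces a surjection on $\Ext^t(-,\nabla(\mu))$.
\end{proof}

\begin{cor}\label{top}
Let $t=h_q(n,r)$ and $D=\fl{r/\ell}$. Suppose that $\Ext^t(X,\nabla(\mu))\neq0$ for an $S_q(n,r)$-module $X$ and $\mu\in\Lambda^+(n,r)$.
\begin{enumerate}
\item If $\mu$ has type $(j,m)$ with $m\leq n$, then $t\leq(j-1)D+h^+(m,D)$.
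\item In all cases, $t\leq(\ell-1)D+h^+(\rho(\mu),D)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{detect} we may take $X=E^{\otimes(r-\ell d)}\otimes M^F$, with $M$ polynomial of degree $d\leq D$. Then (1) follows from Theorem \ref{vanishing}.

For (2), let $\mathcal M$ be the set of partitions $\kappa$, of any size and with at most $n$ parts, such that $\Ext^t_G(T\otimes X,\nabla(\kappa))\neq0$ for some tilting module $T$. It contains $\mu$. We claim that it is closed under reductions.

Let $\kappa^-$ be a reduction of $\kappa\in\mathcal M$. Put $U=\Lambda^a$ in case (R1) and $U=E^{\otimes s}$ in case (R2). By Pieri's rule, $\kappa$ is maximal among the labels with its core in a good filtration of $U\otimes\nabla(\kappa^-)$. By (S4) there is a surjection $U\otimes\nabla(\kappa^-)\to\nabla(\kappa)$ whose kernel has a good filtration. Since $\wfd(T\otimes X)\leq t$, it induces a surjection on $\Ext^t(T\otimes X,-)$. Hence
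\[
\Ext^t(U^*\otimes T\otimes X,\nabla(\kappa^-))\simeq\Ext^t(T\otimes X,U\otimes\nabla(\kappa^-))\neq0,
\]
where $U^*$ is the dual on the appropriate side. As $U^*\otimes T$ is tilting, $\kappa^-\in\mathcal M$.

Choose $\kappa\in\mathcal M$ of least size with $\rho(\kappa)=\rho(\mu)$. By Lemma \ref{reduce} it has type $(\ell,\rho(\mu))$. Now Theorem \ref{vanishing}, applied to $\kappa$, gives (2).
\end{proof}

\section{Ringel duality}

\subsection{Partitions with bounded rows}
For a partition $\nu$, let $f_q(\nu)$ be the Weyl filtration dimension of the $G(N)$-module $L(\nu)$, for any $N\geq|\nu|$. By (S2) it does not depend on $N$. For $q=1$ we write $f(\nu)$.

\begin{lem}\label{dual}
We have
\[
h_q(n,r)=\max\{f_q(\nu):|\nu|=r,\ \nu_1\leq n\}.
\]
If $\nu$ attains this maximum $t$, then $\Ext^t_{G(n)}(X,\nabla(\nu'))\neq0$ for some $S_q(n,r)$-module $X$.
\end{lem}
\begin{proof}
Let $t$ be the right-hand side, attained at $\nu$. Since $\gfd L(\nu)=t$, there is a partition $\sigma\leq\nu$ with $\Ext^t_{G(N)}(\Delta(\sigma),L(\nu))\neq0$. The composition factors of $\Delta(\nu)$ have labels with first part at most $n$, so its radical has good filtration dimension at most $t$. It follows that $\Ext^t(\Delta(\sigma),\Delta(\nu))\neq0$. By (S3), $\Ext^t_{G(n)}(\nabla(\sigma'),\nabla(\nu'))\neq0$. This proves $h_q(n,r)\geq t$ and the second assertion.

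Conversely, let $u=h_q(n,r)$ and $\Ext^u(X,\nabla(\mu))\neq0$. As in Lemma \ref{detect}, we may replace $X$ by its injective hull over $S_q(n,r)$, and then by a factor $\nabla(\lambda)$ of a good filtration. By (S3), $\gfd\Delta(\mu')\geq u$. So $\Delta(\mu')$ has a composition factor $L(\kappa)$ with $f_q(\kappa)\geq u$, and $\kappa_1\leq\mu'_1\leq n$.
\end{proof}

\subsection{Tensor products and Frobenius twists}
For $q=1$ the next lemma follows from the compatibility of Ringel duality with tensor products and Frobenius twists, due to Cha{\l}upnik \cite{Ch}; see also Touz\'e \cite{Tz}. We give a proof for all $q$.

\begin{lem}\label{steinberg}
Let $\sigma$ and $\tau$ be partitions.
\begin{enumerate}
\item Over $G(N)$ with $N\geq|\sigma|+|\tau|$, we have $\wfd(L(\sigma)\otimes L(\tau))=f_q(\sigma)+f_q(\tau)$.
\item $f_q(\ell\tau)=(\ell-1)|\tau|+f(\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
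(1) Subadditivity gives one inequality. For the other, restrict to the Levi subgroup with blocks of sizes $N_1\geq|\sigma|$ and $N_2\geq|\tau|$. Take the component of $L(\sigma)$ of bidegree $(|\sigma|,0)$ and the component of $L(\tau)$ of bidegree $(0,|\tau|)$. Their tensor product is a direct summand of the restriction. It has the character of the simple module $L(\sigma)\boxtimes L(\tau)$, so it is that module. By the K\"unneth formula its Weyl filtration dimension is $f_q(\sigma)+f_q(\tau)$.

(2) Let $d=|\tau|$, $N\geq\ell d$ and $M=\bar L(\tau)$. We compute $\Ext^*(M^F,\Lambda^\alpha)$ from the resolution (\ref{bar}). By (S6), $\Hom(M^F,S^\gamma)=0$ unless $\ell$ divides all parts of $\gamma$. So these extension groups vanish unless $\alpha=\ell\beta$ for some $\beta$.

The $\ell$-th powers of the standard generators of the symmetric algebra $S(E)$ generate a subalgebra isomorphic to $S(\bar E)^F$. This inclusion gives injections
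\[
\Hom_{\bG}(M,\bar S^\gamma)\to\Hom_G(M^F,S^{\ell\gamma}),
\]
which are bijections by (S6) and commute with the differentials. A composition $\gamma$ with $t$ parts sits in degree $d-t$ on the left and in degree $\ell d-t$ on the right. Hence
\[
\Ext^i_{\bG}(M,\bar\Lambda^\beta)\simeq\Ext_G^{i+(\ell-1)d}(M^F,\Lambda^{\ell\beta}),
\]
and the claim follows from Section \ref{fd}.
\end{proof}

The composition factors $L(\nu)$ of $L(\sigma)\otimes L(\tau)$ satisfy $\nu_1\leq\sigma_1+\tau_1$. So Lemmas \ref{dual} and \ref{steinberg}, together with (S5), give
\begin{align}
h_q(n+n',r+r')&\geq h_q(n,r)+h_q(n',r'),\label{super}\\
h_q(\ell m,\ell d)&\geq(\ell-1)d+h(m,d),\label{frob}\\
f_q(\nu)&=f_q(\nu^0)+(\ell-1)|\nu^1|+f(\nu^1).\label{fst}
\end{align}
By (\ref{super}) with $n'=1$, the number $h_q(n,r)$ is weakly increasing in $n$, and
\begin{equation}\label{plus}
h^+(m-1,d)\leq h(m,d)\qquad\text{for }m\geq1.
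\end{equation}

\section{Global dimensions of Schur algebras}

\subsection{Blocks}
Let $\gamma$ be an $\ell$-core with at most $n$ parts, and let $r=|\gamma|+\ell w$. By (S4), the partitions with core $\gamma$ define a direct factor $B$ of $S_q(n,r)$. Suppose that the $n$ beads of $\gamma$ occupy exactly $j$ runners, and that the least occupied of these carries $m$ beads.

\begin{thm}\label{blocks}
We have
\[
2(j-1)w\leq\gldim B\leq2(j-1)w+2h^+(m,w).
\]
In particular, $\gldim B=2(j-1)w$ if $p=0$, if $w<p$, or if $m=1$.
\end{thm}
\begin{proof}
Let $t$ be the largest Weyl filtration dimension of a $B$-module, so that $\gldim B=2t$. Every label $\lambda$ of $B$ has type $(j,m)$. Moreover $|\lambda^1|\leq w$, because $\lambda^0$ also has core $\gamma$. So Lemma \ref{detect} and Theorem \ref{vanishing} give the upper bound.

For the lower bound, take $\mu$ as in Lemma \ref{paths}. By Lemma \ref{ribbon}, the module $\nabla(\mu)\otimes((\bar E^*)^F)^{\otimes w}$ is built from objects $\nabla(\lambda)[-s]$, one for each sequence of $w$ successive $1$-moves. The factors with $\lambda=\gamma$ all have $s$ of the same parity, and $s=(j-1)w$ occurs among them. So all connecting maps vanish when we apply $\Hom(\Delta(\gamma),-)$, and
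\[
\Ext^{(j-1)w}\bigl(\Delta(\gamma)\otimes(\bar E^F)^{\otimes w},\nabla(\mu)\bigr)\neq0.
\]
The first argument is polynomial of degree $r$, and $\nabla(\mu)$ is a $B$-module. Hence $t\geq(j-1)w$. In the three special cases, the algebras $S(m,e)$ with $e\leq w$ are semisimple, so $h^+(m,w)=0$.
\end{proof}

We do not determine $\gldim B$ for every individual block in positive characteristic. For the whole algebra the answer is complete.

\subsection{The Main Theorem}

\begin{thm}\label{main}
Let $n\geq1$, $r\geq0$ and $D=\fl{r/\ell}$. Then $\gldim S_q(n,r)=2h_q(n,r)$, where $h_q(n,r)$ is given as follows.
\begin{itemize}
\item[(a)] If $n<\ell$, then $h_q(n,r)=(n-1)D$.
\item[(b)] If $n=\ell$ and $\ell\nmid r$, then $h_q(n,r)=(\ell-2)D$ for $\ell\geq3$, and $h_q(n,r)=\fl{r/(2p)}$ for $\ell=2$. The last expression is read as zero if $p=0$.
\item[(c)] In all other cases write $n=\ell m+n_0$, where $0\leq n_0<\ell$ if $\ell\mid r$, and $1\leq n_0\leq\ell$ if $\ell\nmid r$. Then
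\[
h_q(n,r)=\max_{0\leq d\leq D}\bigl((\ell-1)d+h(m,d)+h_q(n_0,r-\ell d)\bigr).
\]
\end{itemize}
\end{thm}

In (c), the last term is given by (a), by (b), or by the convention for $n_0=0$. The middle term is zero if $p=0$, and is otherwise given by the case $q=1$ of the theorem, with $1\leq m<n$. So the theorem determines all values. Part (a) and the case $n=2$ are due to Parker \cite{Pa1,Pa2}; we include their proofs, which are now short.

\begin{proof}
The first assertion is (\ref{twice}). Put $t=h_q(n,r)$. Choose $\nu$ attaining the maximum in Lemma \ref{dual}, and put $\mu=\nu'$. Then Corollary \ref{top} applies to $\mu$.

{\bf Case (a):} Whenever $n\leq\ell$, every dominant weight has type $(n,1)$, and so $t\leq(n-1)D$. Now let $n<\ell$. Let $\gamma\in\Lambda^+(n,r-\ell D)$ be the partition with $\gamma_1-\gamma_n\leq1$. It is a core, since $|\gamma|<\ell$. Its beads differ by at most $n$, so they occupy $n$ runners. Theorem \ref{blocks} gives $t\geq(n-1)D$.

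{\bf Case (c):} Let $R$ be the right-hand side. Then $t\geq R$ by (\ref{super}) and (\ref{frob}).

We have $\rho(\mu)\leq m$. Otherwise $n_0=\ell$ and all cluster sizes of $\mu$ are divisible by $\ell$; this gives $\ell\mid r$, contrary to the choice of $n_0$.

Suppose that $\rho(\mu)<m$. Corollary \ref{top}(2) and (\ref{plus}) give
\[
t\leq(\ell-1)D+h^+(m-1,D)\leq(\ell-1)D+h(m,D)\leq R.
\]
The last step uses $h_q(n_0,r-\ell D)\geq0$, which holds because $n_0\geq1$ or $r=\ell D$.

Suppose that $\rho(\mu)=m$. For $v\geq1$, the difference $\nu_v-\nu_{v+1}$ is the multiplicity of $v$ as a part of $\mu$. In terms of the cluster sizes $a_i$ of $\mu$, we therefore have
\[
\nu^1_1\leq\sum_i\fl{a_i/\ell}=m,\qquad\nu^0_1\leq\sum_i\bigl(a_i-\ell\fl{a_i/\ell}\bigr)=n_0.
\]
Put $d=|\nu^1|$. By (\ref{fst}) and Lemma \ref{dual},
\[
t=f_q(\nu)\leq h_q(n_0,r-\ell d)+(\ell-1)d+h(m,d)\leq R.
\]

{\bf Case (b):} The $\ell$ beads of $\mu$ have sum $r+\binom\ell2$. As $\ell\nmid r$, they do not occupy all runners.

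If $\ell\geq3$, then $\mu$ has type $(\ell-1,1)$, so $t\leq(\ell-2)D$. On the other hand, $t\geq h_q(\ell-1,r)=(\ell-2)D$.

If $\ell=2$, then $\mu$ has type $(1,2)$, so $t\leq h^+(2,D)$. Here $E$ is the Steinberg module. The functor $M\mapsto E\otimes M^F$ is an equivalence onto a sum of blocks and preserves Weyl modules (\cite[II.10.5]{Ja}, \cite{Cox}). Apply it in degree $e\leq D$ and tensor with the $(D-e)$-th power of the determinant. This gives $t\geq h(2,e)$, so $t=h^+(2,D)$.

For $p=0$ this number is zero, and for odd $p$ it is $\fl{D/p}$ by (a). For $p=2$, the upper bound in Case (a) gives $h(2,e)\leq\fl{e/2}$, and (\ref{frob}) gives equality for even $e$. So $t=\fl{D/p}=\fl{r/(2p)}$ for all $p>0$.
\end{proof}

\section{Applications: Closed formulas and related algebras}

\subsection{Classical Schur algebras}
Let $q=1$ and $p>0$. Put $b(0,0)=0$ and $b(m,e)=(m-1)\fl{e/p}$ for $1\leq m<p$. For $p=2$ put also $b(2,e)=\fl{e/4}$.

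\begin{cor}\label{formula}
We have
\[
\gldim S(n,r)=2\max\sum_{i\geq0}\bigl((p^i-1)k_i+b(m_i,k_i)\bigr),
\]
the maximum being taken over all pairs $(m_i,k_i)$ on which $b$ is defined, with $\sum k_ip^i=r$ and $\sum m_ip^i\leq n$. In particular, formula {\rm(\ref{closed})} holds.
\end{cor}
\begin{proof}
Theorem \ref{main} shows that $h(m,e)\geq b(m,e)$. Iterating (\ref{frob}) gives $h(p^im,p^ie)\geq(p^i-1)e+h(m,e)$. So by (\ref{super}), each of the sums is at most $h(n,r)$.

We show by induction on $n$ that one of them equals $h(n,r)$. In cases (a) and (b) of Theorem \ref{main}, we have $h(n,r)=b(m_0,r)$ for some $m_0\leq n$. In case (c), take $d$ attaining the maximum. Then $h(n_0,r-pd)=b(m_0,r-pd)$ for some $m_0\leq n_0$, and this is the term with $i=0$. Write $h(m,d)$ as such a sum, by induction. Raising each index in it by one adds exactly $(p-1)d$.
\end{proof}

\begin{cor}
Let $n=\sum_{i=0}^an_ip^i$, with $n_a\neq0$, and $r=\sum r_ip^i$ be the $p$-adic expansions.
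\begin{enumerate}
\item Totaro's formula $\gldim S(n,r)=2(r-\alpha_p(r))$ holds if and only if $n\geq\sum_{r_i\neq0}p^i$.
\item We have
\[
\gldim S(n,r)\leq2(p-1)\sum_{i=1}^a\fl{r/p^i}+2(n_a-1)\fl{r/p^{a+1}},
\]
with equality if $r_i=0$ for all $i<a$ with $n_i=0$.
\item If $n\neq n_ap^a$, then
\[
\lim_{r\to\infty}\frac{\gldim S(n,r)}{2r}=1-\frac1{p^a}+\frac{n_a-1}{p^{a+1}}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
(1) A sum in Corollary \ref{formula} equals $r-\sum(k_i-b(m_i,k_i))$. Since $\alpha_p(e)\leq e-(p-1)\fl{e/p}$, we have $e-b(m,e)\geq\alpha_p(e)$, with equality exactly when $e<p$. Also $\sum\alpha_p(k_i)\geq\alpha_p(r)$. So the sum is at most $r-\alpha_p(r)$, with equality if and only if $k_i=r_i$ for all $i$. This choice is available precisely when $n\geq\sum_{r_i\neq0}p^i$.

(2) Call the right-hand side $2U(r)$. Under the condition on the digits, we may take $m_i=n_i$ for all $i$, $k_i=r_i$ for $i<a$, and $k_a=\fl{r/p^a}$. This gives the sum $U(r)$. For the inequality we may increase $n$ to $(n_a+1)p^a-1$. Then $h(n,r)=U(r)$ by induction on $a$, the maximum in Theorem \ref{main}(c) being attained at $d=D$.

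(3) By (2) and (\ref{plus}), we have $U(p^a\fl{r/p^a})\leq h(n,r)\leq U(r)$.
\end{proof}

\noindent{\bf Example.} Let $p=2$. Then
\[
\gldim S(4,r)=\begin{cases}3r/2&\text{if }r\equiv0\pmod4,\\ r+2\fl{r/8}&\text{if }r\equiv2\pmod4,\\ r-1&\text{if $r$ is odd,}\end{cases}
\]
and $\gldim S(5,r)=6\fl{r/4}$ for $r\geq4$. The table lists further values of $\gldim S(n,r)$. Its first two rows agree with Parker's results, and its last row is Totaro's formula.
\[
\begin{array}{|c|ccccccccc|}
\hline
r&8&9&10&11&12&13&14&15&16\\
\hline
n=2&8&4&10&4&12&6&14&6&16\\
n=3&8&8&10&10&12&12&14&14&16\\
n=4&12&8&12&10&18&12&16&14&24\\
n=5&12&12&12&12&18&18&18&18&24\\
n=6&12&12&14&12&18&18&20&18&24\\
n=7&12&12&14&14&18&18&20&20&24\\
n=8&14&12&14&14&18&18&20&20&28\\
\hline
n\geq r&14&14&16&16&20&20&22&22&30\\
\hline
\end{array}
\]

\subsection{Integral Schur algebras}
The algebra $S_{\mathbb Z}(n,r)$ is free of finite rank over $\mathbb Z$, so its global dimension is the supremum of the projective dimensions of its simple modules. Each simple module is annihilated by a prime $p$. By change of rings, its projective dimension is one more than over $S_{\mathbb F_p}(n,r)$. Hence
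\[
\gldim S_{\mathbb Z}(n,r)=1+\max_p\gldim S_{\mathbb F_p}(n,r).
\]
Primes $p>r$ contribute zero to the maximum, and Corollary \ref{formula} evaluates the remaining terms.

\subsection{Generalized Schur algebras}
Let $q$ be arbitrary again, and let $N\geq r$. Let $\Pi$ be the saturated set of all partitions of $r$ with rows of length at most $n$. Let $\widehat\Pi$ be the set of their complements in the rectangle with $N$ rows and $n$ columns.

\begin{cor}
The algebras $S_q(N,r)/I_\Pi$ and $S_q(N,Nn-r)/I_{\widehat\Pi}$ have global dimension $2h_q(n,r)$, as given by Theorem \ref{main}.
\end{cor}
\begin{proof}
For $\nu\in\Pi$, the groups $\Ext^*(L(\nu),\nabla(\sigma))$ vanish unless $\sigma\leq\nu$. So by (S1), the Weyl filtration dimension of $L(\nu)$ over the first algebra is $f_q(\nu)$. Now apply Lemma \ref{dual} and \cite{MO}. The two algebras are isomorphic by the main theorem of \cite{FHK}.
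\end{proof}

\end{document}
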